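\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[a4paper, margin=3cm]{geometry}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbf{P}}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{remark}[subsubsection]{Remark}

\title{Relations among Chern classes at the characteristic}
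\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Sur un corps parfait de caractéristique $p$, toute relation modulo $p$
vérifiée par les classes de Chern des variétés presque complexes de
dimension complexe $n$ vaut dans l'anneau de Chow de toute variété lisse de
dimension $n$. On détermine plus généralement toutes les congruences
universelles modulo $p^a$ pour $a\leq p$.
\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
Over a perfect field of characteristic $p$, every relation modulo $p$
satisfied by the Chern classes of almost complex manifolds of complex
dimension $n$ holds in the Chow ring of every smooth variety of dimension
$n$. In particular, the Wu classes $v_i$ with $pi>n$ vanish as classes of
algebraic cycles. More generally, we determine all the universal congruences
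modulo $p^a$ for $a\leq p$. As an application, a smooth hypersurface of
degree $d$ divisible by $p$ carries a cycle of degree $d/p$ in each
dimension $w$ such that $p(w+1)\leq n+1$.
\end{abstract}

\tableofcontents

\bigskip

This article is about the congruences which the Chern classes of a smooth
variety satisfy merely because of its dimension. In topology they are well
understood modulo a prime $p$. The Wu class $v_i$ of a closed almost complex
manifold of complex dimension $n$ represents the reduced power $P^i$ under
Poincaré duality, so that it vanishes for $pi>n$ \cite{wu}. Brown and
Peterson \cite{brown-peterson} showed that relations of this kind account
for all the others.

The Chern classes of a smooth algebraic variety belong to its Chow ring, and
the same problem can be posed there. The topological proof then shows only
that $v_i$ is numerically trivial modulo $p$, and the statement itself is
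false in general: on a conic without rational points, $v_1=c_1$ is not
divisible by $2$. On the other hand, Mumford \cite{mumford} observed that in
characteristic $2$ a curve over a perfect field has a canonical theta
characteristic. We show that this is the first instance of a general fact.
\emph{Over a perfect field of characteristic $p$, the universal relations
among Chern classes in Chow rings modulo $p$ are exactly the topological
ones.} The precise statement, theorem~\ref{theorem-main}, allows auxiliary
vector bundles and does not require the variety to be proper. It also
identifies all the universal congruences modulo $p^a$ for $a\leq p$, and for
every $a$ in a range of codimensions. Outside this range, the case $a>p$ is
not decided here.

I do not know of a place where this statement was conjectured. Apart from
Mumford's observation, the closest earlier work known to me is a note by
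Rost \cite{rost}, who uses the Frobenius morphism to compare the index of a
variety over a perfect field with its Todd number (see
\cite[Remark~9.2]{haution}). It concerns degrees of zero-cycles. The
Steenrod operations on Chow groups \cite{voevodsky,brosnan} are now
available at the characteristic \cite{primozic,annala-elmanto}, and the
algebra of all operations has been computed by Bachmann and Hopkins
\cite{bachmann-hopkins}. There is also a Wu formula in syntomic cohomology
\cite{carmeli-feng}. These results do not supply the duality which is
missing for Chow groups, and we shall not use them. Reduced powers will act
only on polynomials.

The divisibility comes from one elementary fact. Let $D\to Z$ be a finite
flat morphism of degree $p^s$ such that $\OO_D^p\subset\OO_Z$. A function
field in $w$ variables over a perfect field has degree $p^w$ over its
subfield of $p$-th powers, so the inverse image of a cycle of dimension $w$
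is divisible by $p^{s-w}$. This is recorded in
section~\ref{section-height-one}. The main construction, given in
section~\ref{section-jets}, attaches such morphisms to an arbitrary smooth
variety. We use the space of jets of order $p-1$ as an infinitesimal
substitute for the $p$-fold product on which power operations are based. Its
weighted projectivisation is the jet bundle of Green and Griffiths
\cite{green-griffiths}. In characteristic $p$, translation of the parameter
defines on it a foliation of rank one, and hence an inseparable quotient of
degree $p$ (cf.~\cite{ekedahl}). We iterate this construction $s$ times and
cut out the locus where the resulting morphism of degree $p^s$ satisfies
$\OO_D^p\subset\OO_Z$.

Integration along one step of this tower is a residue, which modulo $p$
transforms $v_{i-1}$ into $\pm v_i$. This computation is purely algebraic
and is done beforehand, in section~\ref{section-congruences}. The two
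ingredients are combined in section~\ref{section-vanishing}. In
section~\ref{section-completeness}, a count based on Milnor's work on
complex cobordism shows that the congruences so obtained are all there are.

Finally, section~\ref{section-examples} gives two applications: an algebraic
form of a theorem of Massey, and the existence of cycles of small degree on
all smooth complete intersections of degree divisible by $p$ and of large
enough dimension.

\section{Universal congruences}
\label{section-congruences}

We fix a prime number $p$ and put $\Lambda=\mathbf{Z}_{(p)}$. All Chow
groups are taken with coefficients in $\Lambda$, which does not affect
divisibility by powers of $p$. A bar over a ring denotes reduction modulo
$p$. We write $x^+=\max(x,0)$.

\subsection{Statement of the theorem}

We fix an integer $n\geq 1$ and a list, possibly empty, of positive integers
$r_1,\dots,r_m$. Let $A$ be the graded polynomial ring over $\Lambda$ in the
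Chern classes of formal vector bundles $T,F_1,\dots,F_m$ of ranks
$n,r_1,\dots,r_m$, the class $c_i$ having degree $i$.

\begin{definition}
A \emph{realisation} over a field $k$ is a smooth separated $k$-scheme $X$
of finite type and pure dimension $n$, equipped with vector bundles of ranks
$r_1,\dots,r_m$. By substituting the tangent bundle for $T$, one associates
to $P\in A$ a class $P(X)\in\CH^\star(X)$. We say that $P$ is
\emph{universally divisible by $p^a$} if $P(X)\in p^a\CH^\star(X)$ for every
realisation over every perfect field of characteristic $p$.
\end{definition}

\begin{theorem}\label{theorem-main}
Let $P\in A$ be homogeneous of degree $j\leq n$, let $w=n-j$, and let
$a\geq 1$. Assume that $a\leq p$, or else that $j<(p-1)(w+p+1)$. The
following conditions are equivalent:
\begin{enumerate}
\item[(i)] $P$ is universally divisible by $p^a$;
\item[(ii)] for every projective realisation $M$ over $\mathbf{C}$ and all
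divisor classes $x_1,\dots,x_w$ on $M$, the degree of $P(M)x_1\cdots x_w$ is
divisible by $p^a$.
\end{enumerate}
If $a=1$, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $P$ vanishes in $H^{2j}(M,\Fp)$ for every closed almost complex
manifold $M$ of complex dimension $n$ equipped with complex vector bundles
of ranks $r_1,\dots,r_m$.
\end{enumerate}
\end{theorem}

The proof will be completed in \S\ref{subsection-end}.

\subsection{Wu classes}

In this section, $R$ denotes a polynomial ring over $A$ in finitely many
variables of degree $1$, which we regard as the first Chern classes of
formal line bundles. A \emph{formal bundle} over $R$ is an integral linear
combination of tensor products of $T$, the $F_i$, these line bundles and
their inverses. We write tensor products multiplicatively. A formal bundle
$V$ has a rank, Chern classes in $R$, and Chern roots counted with signs.
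These roots are integral linear forms in the new variables and the roots of
$T,F_1,\dots,F_m$. If the coefficients of $V$ are nonnegative, we say that
$V$ is \emph{effective} and denote by $e(V)\in R$ the product of its roots.

Let $\phi=z+b_1z^p+b_2z^{p^2}+\cdots$ be an additive power series with
coefficients in $\Fp$. It defines a continuous ring endomorphism, also
denoted by $\phi$, of the completion of $\bar R$ with respect to the degree:
in terms of roots, each linear form $\ell$ is sent to $\phi(\ell)$.

\begin{definition}
For a formal bundle $V$ with roots $\ell$, we put
\[\td_\phi(V)=\prod_\ell\Bigl(\frac{\ell}{\phi(\ell)}\Bigr)^{\pm1}
\qquad\text{and}\qquad \phi_V(f)=\phi(f)\,\td_\phi(V)\;.\]
Let $\sigma=z+z^p$ and let $\chi=z-z^p+z^{p^2}-\cdots$ be its inverse for
composition. We denote by $\chi_V^{(i)}$ the component of $\chi_V$ which
raises the degree by $i(p-1)$. The \emph{Wu classes} of $V$ are
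$v_i(V)=\chi_V^{(i)}(1)$, and $v(V)=\td_\chi(V)$ is their sum.
\end{definition}

These are the usual Wu classes, in the description of Atiyah and Hirzebruch
\cite{atiyah-hirzebruch}. The operators $\sigma_V$ and $\chi_V$ are inverse
to each other. If $E$ is effective, then
\begin{equation}\label{equation-euler}
\phi_V(e(E)f)=e(E)\,\phi_{V-E}(f)\;.
\end{equation}

\subsection{Residues}

We adjoin to $R$ a new variable $t=c_1(L)$.

\begin{definition}
Let $V=\sum_l V_lL^l$, where the $V_l$ are formal bundles over $R$ and the
integers $l$ are prime to $p$. The product $e(V)$ of the roots of $V$, with
their signs as exponents, is an invertible element of $R((t^{-1}))$. For
$f\in R[t]$, we denote by $\Res_V(f)\in R$ the coefficient of $t^{-1}$ in
$f/e(V)$.
\end{definition}

The map $\Res_V$ is $R$-linear and homogeneous of degree $1-\rk V$. It
therefore extends to the completions. If $V$ is effective, it vanishes on
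the multiples of $e(V)$.

\begin{lemma}\label{lemma-residue}
For every formal bundle $U$ over $R$, one has
$\phi_U(\Res_V f)=\Res_V(\phi_{U+V}f)$ modulo $p$.
\end{lemma}

By linearity we may assume $U=0$. Let $x$ stand for the independent roots
and variables which occur in $R$. In the ring $\Fp((t))[[x]]$, the element
$\Res_Vf$ is the residue in $t$ of $f/e(V)$, taken coefficient by
coefficient. The substitution $x\mapsto\phi(x)$ commutes with this residue.
The substitution $t\mapsto\phi(t)$ does not change it, because residues are
invariant under change of parameter and $\phi'(t)=1$. Hence
$\phi(\Res_Vf)$ is the residue of
$\phi(f)/\phi(e(V))=\phi_V(f)/e(V)$. (This use of residues goes back to
Bullett and Macdonald \cite{bullett-macdonald}.)

\begin{definition}\label{definition-step}
Let $\rho=1+L+\dots+L^{p-1}$. Let $U$ be a formal bundle over $R$ of rank
$u\geq 0$. We put $\kappa=(p-1)(u+1)-1\geq 0$ and
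\[U'=U\rho-1-L^{-1}-\kappa L\;,\qquad
I_U(f)=\Res_{U(\rho-1)}(t^\kappa f)\;.\]
\end{definition}

Thus $U'$ is a formal bundle of rank $u-p$ over $R[t]$, and
$I_U\colon R[t]\to R$ is $R$-linear of degree $p-1$.

\begin{proposition}\label{proposition-step}
The following identities hold modulo $p$:
\begin{enumerate}
\item[(1)] $\phi_U(I_Uf)=I_U\bigl(\phi_{U'}(f)\cdot t/\phi(t)\bigr)$;
\item[(2)] $I_U(v_{i-1}(U'))=(-1)^u\,v_i(U)$ for all $i\geq 1$.
\end{enumerate}
\end{proposition}

By lemma~\ref{lemma-residue} and \eqref{equation-euler}, the left hand side
of (1) is $I_U(\phi_{U\rho-\kappa L}f)$. This gives (1), since
$\td_\phi(1+L^{-1})=t/\phi(t)$.

To obtain (2), we apply (1) with $\phi=\chi$ and
$f=t/\sigma(t)=(1+t^{p-1})^{-1}$. As $\chi(f)=\chi(t)/t$, the right hand
side is $I_U(v(U'))$. Let us compute $I_U(f)$. We have
$\prod_{l=1}^{p-1}(\ell+lt)=\ell^{p-1}-t^{p-1}$ modulo $p$. Define $h_i$ by
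$\sum_i h_iy^i=\prod_\ell(1-\ell^{p-1}y)^{\mp1}$, the product being taken
over the roots of $U$. Then
\[\frac{t^\kappa f}{e(U(\rho-1))}
=\frac{(-1)^u}{t}\cdot\frac{t^{p-1}}{1+t^{p-1}}\cdot
\sum_{i\geq0}h_i\,t^{-i(p-1)}\;.\]
Consequently
$I_U(f)=(-1)^u\sum_{i\geq1}(-1)^{i-1}h_i=(-1)^u(1-\sigma_U(1))$. Applying
$\chi_U$, we find $I_U(v(U'))=(-1)^u(v(U)-1)$, whose homogeneous components
are the identities (2).

\section{Morphisms of height one}
\label{section-height-one}

In this section and the next one, $k$ is a perfect field of characteristic
$p$.

\subsection{Chow groups of tame stacks}

A \emph{stack} will be the quotient of an algebraic space of finite type
over $k$ by an affine group scheme of finite type, which may always be taken
to be some $\GL_N$. We use the Chow groups of Edidin and Graham
\cite{edidin-graham} (see also \cite{kresch}). They have the operations of
\cite{fulton} with their usual compatibilities: flat inverse images, finite
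direct images, Chern classes, and localised top Chern classes of vector
bundles with a section. They satisfy excision and homotopy invariance for
torsors under vector bundles. They form a ring when the stack is smooth, and
$\CH_\star(Y\times B\Gm)=\CH_\star(Y)[t]$.

\begin{definition}
A stack is \emph{tame} if the automorphism group schemes of its geometric
points are étale, of order prime to $p$.
\end{definition}

\begin{lemma}\label{lemma-generation}
If $Z$ is tame, the group $\CH_w(Z)$ is generated by the classes of the
integral closed substacks of dimension $w$. In particular, it vanishes for
$w<0$.
\end{lemma}

By noetherian induction and excision, we may assume that $Z$ is integral and
replace it by any nonempty open substack. The residual gerbe at the generic
point corresponds to an extension $\Pi$ of the absolute Galois group of a
field by a finite group $G$ of order prime to $p$. A pro-$p$ Sylow subgroup
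of $\Pi$ meets $G$ trivially, and so does some open subgroup containing it.
After shrinking $Z$, this open subgroup provides a finite étale covering
$f\colon S\to Z$ of degree prime to $p$, with $S$ a scheme. Since
$f_\star f^\star$ is multiplication by a unit of $\Lambda$, the map
$f_\star\colon\CH_w(S)\to\CH_w(Z)$ is surjective, and the lemma follows.

\subsection{Divisibility of inverse images}

\begin{definition}
A finite locally free surjective morphism $g\colon D\to Z$ has \emph{height
one} if the $p$-th power of every local section of $g_\star\OO_D$ belongs to
$\OO_Z$.
\end{definition}

\begin{proposition}\label{proposition-divisibility}
Let $Z$ be a tame stack and let $g\colon D\to Z$ be of height one and of
degree $p^s$. For $w\leq s$, one has
$g^\star\CH_w(Z)\subset p^{s-w}\CH_w(D)$.
\end{proposition}

By lemma~\ref{lemma-generation}, it suffices to consider the class of an
integral closed substack of dimension $w$. Its inverse image is irreducible,
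and its multiplicity can be computed on an integral étale chart. Let $K$ be
the function field of such a chart. As $k$ is perfect, $[K^{1/p}:K]=p^w$.
The fibre of $g$ over $K$ is a local algebra of dimension $p^s$ whose
residue field is contained in $K^{1/p}$. Its length is therefore divisible
by $p^{s-w}$.

\section{The tower of jets}
\label{section-jets}

\subsection{Jets of order $p-1$}

Let $\Delta=\Spec k[z]/(z^p)$. Let $H=\alpha_p\rtimes\Gm$ be the group
scheme of the transformations $z\mapsto\lambda z+\varepsilon$ with
$\varepsilon^p=0$. It acts on $\Delta$, and $\Delta=H/\Gm$.

Let $Y$ be a smooth tame stack of pure dimension $N\geq1$. We denote by
$J(Y)$ the stack of morphisms $\Delta\to Y$. Evaluation at the origin is a
smooth affine morphism $J(Y)\to Y$. In étale coordinates, its fibre consists
of the vectors $f_1z+\dots+f_{p-1}z^{p-1}$ with $f_l\in\mathbf{A}^N$. Let
$J^\circ(Y)$ be the complement of the constant jets. This open substack is
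stable under $H$, since it is stable under $H_{\mathrm{red}}=\Gm$.

\begin{definition}
We put $\mathcal M(Y)=[J^\circ(Y)/H]$ and
$\mathcal C(Y)=[(J^\circ(Y)\times\Delta)/H]=[J^\circ(Y)/\Gm]$. Evaluation
and projection give morphisms
\[Y\overset{\ev}{\longleftarrow}\mathcal C(Y)
\overset{g}{\longrightarrow}\mathcal M(Y)\;.\]
The representation of $H$ spanned by $1$ and $z$ defines a subbundle
$\mathcal A\subset g_\star\OO$ of rank $2$. We denote by $L$ the line bundle
$\mathcal A/\OO$ on $\mathcal M(Y)$, and put $t=c_1(L)$ and
$\rho=1+L+\dots+L^{p-1}$.
\end{definition}

The morphism $\ev$ is smooth. The morphism $g$ is a twisted form of
$\Delta$, so it has degree $p$ and height one, and the algebra $g_\star\OO$
is generated by $\mathcal A$. From now on, inverse images of vector bundles
will often be left implicit.

\begin{lemma}\label{lemma-tame}
The stack $\mathcal M(Y)$ is smooth and tame, of pure dimension $pN-1$.
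\end{lemma}

If $Y=[S/G]$ with $G$ a general linear group, then $J(Y)=[J(S)/J(G)]$. So
$\mathcal M(Y)$ is open in $[J(S)/(J(G)\rtimes H)]$ and is a stack in our
sense. It is smooth of dimension $pN-1$, because $J^\circ(Y)$ is smooth of
dimension $pN$ and is an $H$-torsor over it.

Let $f$ be a nonconstant jet over an algebraically closed field. The Lie
algebra of its automorphism group scheme in $\mathcal M(Y)$ consists of the
vector fields $(b+cz)\partial_z$ such that $(b+cz)f'(z)=0$ modulo $z^p$. In
étale coordinates, $f'$ is a nonzero vector of polynomials of degree at most
$p-2$. Its product with $b+cz$ has degree less than $p$, so it vanishes only
for $b=c=0$. The automorphism group scheme is thus étale.

As $H$ and $\Gm$ have the same points with values in a field, the order of
this group can be computed in $\mathcal C(Y)$. There it maps to the
automorphism group of $f(0)$ in $Y$. The kernel is contained in $\mu_l$ for
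any $l$ such that $f_l\neq0$, and $1\leq l\leq p-1$. The order is therefore
prime to $p$.

\begin{lemma}\label{lemma-k-theory}
In $K_0(\mathcal C(Y))$, one has $g^\star g_\star G=G\rho$ for every vector
bundle $G$ on $\mathcal C(Y)$, and this remains true after any base change
of $g$. Moreover,
\[g^\star T_{\mathcal M(Y)}=T_Y\,\rho-1-L^{-1}+L^{-p}\;.\]
\end{lemma}

The powers of the ideal of the diagonal of $g$ have successive quotients
$L^l$ for $0\leq l\leq p-1$. This gives the first formula.

By truncating jets, we factor $[J(Y)/\Gm]\to Y\times B\Gm$ as a sequence of
torsors under the vector bundles $T_YL^l$ for $1\leq l\leq p-1$. Hence
$T_{\mathcal C(Y)}=T_Y\rho-1$. On the other hand, $\mathcal C(Y)$ is a
divisor in $[(J^\circ(Y)\times\mathbf{A}^1)/H]$, which is smooth over
$\mathcal M(Y)$ with relative tangent bundle $L^{-1}$. This divisor has
equation $z^p=0$ and normal bundle $L^{-p}$. Thus
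$T_{\mathcal C(Y)}+L^{-p}=g^\star T_{\mathcal M(Y)}+L^{-1}$, which gives the
second formula.

\begin{lemma}\label{lemma-bundle}
Let $Y'\to Y$ be a representable morphism with $Y'$ smooth. Then
\[\CH^\star(Y'\times_Y\mathcal C(Y))
=\CH^\star(Y')[t]\big/\bigl(e(T_Y(\rho-1))\bigr)\;.\]
In particular, $\Res_{T_Y(\rho-1)}$ defines a $\CH^\star(Y')$-linear map
from this ring to $\CH^\star(Y')$.
\end{lemma}

By the factorisation just described and homotopy invariance, the Chow ring
of $Y'\times_Y[J(Y)/\Gm]$ is $\CH^\star(Y')[t]$. The constant jets form a
section over $Y'\times B\Gm$ whose normal bundle has class $T_Y(\rho-1)$.
Restriction to this section is inverse to the preceding identification. The
self-intersection formula and excision give the result.

\subsection{Iteration}
\label{subsection-iteration}

For the rest of this section, $Y$ is a smooth $k$-scheme of pure positive
dimension and $E$ is a vector bundle on $Y$. We put $u=\dim Y-\rk E$, and we
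fix an integer $s\geq1$ such that
\begin{equation}\label{equation-range}
u\geq p(s-1)\;.
\end{equation}
Let $Y_0=Y$. For $1\leq i\leq s$, let $Y_i=\mathcal M(Y_{i-1})$ and
$C_i=\mathcal C(Y_{i-1})$. We denote by $\mathcal A_i$, $L_i$, $t_i$ and
$\rho_i$ the objects attached to the $i$-th step. We put $D_0=Y$, $B_s=Y_s$
and
\[D_i=C_1\times_{Y_1}\cdots\times_{Y_{i-1}}C_i\;,\qquad
B_i=C_{i+1}\times_{Y_{i+1}}\cdots\times_{Y_{s-1}}C_s\;.\]
The stack $D=D_s=B_0$ is at the top of two towers:
\[D_s\to D_{s-1}\to\cdots\to D_0=Y\;,\qquad
B_0\to B_1\to\cdots\to B_s=Y_s\;.\]
The morphism $D_i\to D_{i-1}$ is a base change of $\ev\colon C_i\to Y_{i-1}$,
so that all the $D_i$ are smooth. The morphism $B_{i-1}\to B_i$ is a base
change of $g\colon C_i\to Y_i$. The composition $b_i\colon B_i\to Y_s$ is
therefore finite locally free of degree $p^{s-i}$. For a vector bundle $G$
on $B_i$, repeated use of lemma~\ref{lemma-k-theory} gives
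\begin{equation}\label{equation-push-pull}
b_0^\star b_{i\star}G=G\,\rho_{i+1}\cdots\rho_s\quad\text{in }K_0(D)\;.
\end{equation}

Let $U_0=T_Y-E$. We apply definition~\ref{definition-step} successively with
$L_1,\dots,L_s$. This yields classes $U_i=U_{i-1}'$ of rank $u-pi$ and
integers $\kappa_1,\dots,\kappa_s$, which are nonnegative by
\eqref{equation-range}. It also yields a map
\[I=I_{U_0}\circ\cdots\circ I_{U_{s-1}}\colon
\CH^\star(Y)[t_1,\dots,t_s]\to\CH^\star(Y)\;.\]
Finally, we put $N_i=L_1^{-p}+\dots+L_i^{-p}$ and define effective classes
$O_i\in K_0(D_i)$ by $O_0=E$ and
\begin{equation}\label{equation-recursion}
O_i=O_{i-1}+(O_{i-1}+N_{i-1})(\rho_i-1)+\kappa_iL_i\;.
\end{equation}
Solving this recursion, we get
\begin{equation}\label{equation-obstruction}
O_s=E\rho_1\cdots\rho_s+\sum_{i=1}^s\kappa_iL_i\,\rho_{i+1}\cdots\rho_s
+\sum_{i=1}^{s-1}L_i^{-p}(\rho_{i+1}\cdots\rho_s-1)\;.
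\end{equation}
By induction on $i$, lemma~\ref{lemma-k-theory} shows that
\begin{equation}\label{equation-tangent}
T_{Y_i}=U_i+O_i+N_i\quad\text{in }K_0(D_i)\;.
\end{equation}

\begin{proposition}\label{proposition-geometric}
Let $Q$ be a homogeneous polynomial of degree $d$ in the Chern classes of
$U_s+N_s$, with coefficients in $\Lambda$. Let $w=u-s(p-1)-d$ and assume
that $w\leq s$. Then, for every $h\in\CH^\star(Y)[t_1,\dots,t_s]$,
\[e(E)\,I(Qh)\in p^{s-w}\CH^\star(Y)\;.\]
\end{proposition}

The proof occupies the next two subsections.

\subsection{The locus of height one}

The morphism $b_0\colon D\to Y_s$ is a composition of morphisms of height
one, but it need not have height one itself. The last sum in
\eqref{equation-obstruction} accounts for the equations which impose this
condition.

\begin{lemma}\label{lemma-height-one}
There are closed substacks $Z_0\subset\dots\subset Z_{s-1}=Y_s$ with the
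following properties.
\begin{enumerate}
\item[(1)] The morphism $b_i$ has height one over $Z_i$.
\item[(2)] For $1\leq i\leq s-1$, the substack $Z_{i-1}$ is the zero locus
of a section of a vector bundle $G_i$ on $Z_i$. The inverse image of $G_i$
on $b_0^{-1}(Z_i)$ has class $L_i^{-p}(\rho_{i+1}\cdots\rho_s-1)$.
\end{enumerate}
\end{lemma}

The morphism $b_{s-1}\colon C_s\to Y_s$ has height one. Suppose that $Z_i$
has been constructed for some $i\geq1$, and restrict all objects to $Z_i$.
Let $\mathcal B$ be the algebra $b_{i\star}\OO$. We regard the inverse
images of $\mathcal A_i$ and $L_i$ on $B_i$ as $\mathcal B$-modules. By (1),
raising to the $p$-th power is a ring homomorphism $F\colon\mathcal B\to\OO$.
Thus $M=L_i\otimes_{\mathcal B,F}\OO$ is a line bundle on $Z_i$, and its
inverse image on $B_i$ is $L_i^p$.

The $\mathcal B$-algebra $b_{i-1,\star}\OO$ is generated by $\mathcal A_i$,
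and the $p$-th power of a section of $\mathcal A_i$ lies in $\mathcal B$.
Consider the map $\mathcal A_i\to\mathcal B/\OO$ given by $x\mapsto x^p$. It
is additive and $F$-linear, and it vanishes on the submodule
$\mathcal B\subset\mathcal A_i$. It therefore induces an $\OO$-linear map
$M\to\mathcal B/\OO$, that is, a section of the vector bundle
\[G_i=M^{-1}\otimes\mathcal B/\OO\;.\]
We let $Z_{i-1}$ be its zero locus. Over $Z_{i-1}$, the $p$-th powers of the
sections of both $\mathcal B$ and $\mathcal A_i$ lie in $\OO$, so $b_{i-1}$
has height one. The class of the inverse image of $G_i$ is given by
\eqref{equation-push-pull}.

\subsection{Integration along the tower}

We now prove proposition~\ref{proposition-geometric}. Consider the following
vector bundle on $Y_s$:
\[\mathcal E=b_{0\star}E\oplus
\bigoplus_{i=1}^s(b_{i\star}L_i)^{\oplus\kappa_i}\;.\]
By \eqref{equation-push-pull}, \eqref{equation-obstruction} and
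lemma~\ref{lemma-height-one}, the inverse image of $\mathcal E+\sum G_i$ on
$b_0^{-1}(Z_0)$ is $O_s$. By \eqref{equation-tangent}, the inverse image of
$\Theta=T_{Y_s}-\mathcal E-\sum G_i\in K_0(Z_0)$ is then $U_s+N_s$. In
particular, $\Theta$ has rank $u-s(p-1)$.

Starting from $e(\mathcal E)\cap[Y_s]$, we apply successively the localised
top Chern classes of $G_{s-1},\dots,G_1$ defined by their sections. We then
apply the polynomial $Q$ in the Chern classes of $\Theta$. The result is a
class $y\in\CH_w(Z_0)$.

Take the flat inverse image of $y$ on $b_0^{-1}(Z_0)$ and push it forward to
$D$. Localised top Chern classes commute with flat inverse images and become
ordinary top Chern classes after direct image
\cite[Proposition~14.1]{fulton}. The Chern classes of $b_0^\star G_i$ and of
$b_0^\star\Theta$ are restrictions of Chern classes on $D$. By the
projection formula, the class obtained is therefore
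$e(O_s)\,Q\in\CH^\star(D)$. The stack $Z_0$ is tame by
lemma~\ref{lemma-tame}, and over it $b_0$ has height one and degree $p^s$.
Proposition~\ref{proposition-divisibility} thus gives
\begin{equation}\label{equation-upstairs}
e(O_s)\,Q\,h\in p^{s-w}\CH^\star(D)\;.
\end{equation}

Let $\pi_i\colon\CH^\star(D_i)\to\CH^\star(D_{i-1})$ be the linear map
$\Res_{T_{Y_{i-1}}(\rho_i-1)}$ of lemma~\ref{lemma-bundle}. From
\eqref{equation-recursion} and \eqref{equation-tangent}, we get an identity
of Laurent series in $t_i^{-1}$:
\[\frac{e(O_i)}{e(T_{Y_{i-1}}(\rho_i-1))}
=e(O_{i-1})\,\frac{t_i^{\kappa_i}}{e(U_{i-1}(\rho_i-1))}\;.\]
Hence $\pi_i(e(O_i)f)=e(O_{i-1})\,I_{U_{i-1}}(f)$ for every polynomial $f$.
Applying $\pi_1\circ\dots\circ\pi_s$ to \eqref{equation-upstairs} finishes
the proof.

\begin{remark}
Let $p=2$, let $Y$ be a surface, and take $E=0$, $s=2$ and $Q=h=1$. Then
$\kappa_1=2$, $\kappa_2=0$ and $I_{U_1}(1)=-c_1(U_1)=-2c_1-t_1$. Since
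$I_{U_0}(1)=-c_1$ and $I_{U_0}(t_1)=c_1^2-c_2$, we find $I(1)=c_1^2+c_2$.
The proposition says that this zero-cycle is divisible by $4$, in agreement
with Noether's formula.
\end{remark}

\section{Vanishing of the Wu classes}
\label{section-vanishing}

\subsection{Divisible lifts}

\begin{theorem}\label{theorem-lifts}
Let $f\in\bar A$ be homogeneous of degree $d$. Let $i\geq1$ be such that the
integer $w=n-d-i(p-1)$ satisfies $0\leq w<i$, and let $b=\min(i-w,p)$. Then,
for every finite sequence $i_2,\dots,i_l$ of natural numbers, possibly
empty, the element
\[\chi_T^{(i_l)}\cdots\chi_T^{(i_2)}\chi_T^{(i)}(f)\in\bar A\]
has a homogeneous lift to $A$ which is universally divisible by $p^b$.
\end{theorem}

We begin by writing $f$ as the direct image of an Euler class. The Segre
classes $\bar c_j$, defined by $\sum\bar c_j=1/\sum c_j$, generate the ring
$A$. By linearity, we may assume that
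$f=\bar c_{d_1}(V_1)\cdots\bar c_{d_\nu}(V_\nu)$, where each $V_\alpha$ is
one of $T,F_1,\dots,F_m$. Let $R$ be obtained from $A$ by adjoining the
first Chern classes of line bundles $M_1,\dots,M_\nu$, and put
\[E=\sum_\alpha(\rk V_\alpha-1+d_\alpha)M_\alpha\;,\qquad
U_0=T+\sum_\alpha(V_\alpha M_\alpha-1)-E\;,\]
\[q=\Res_{V_1M_1}\circ\cdots\circ\Res_{V_\nu M_\nu}\colon R\to A\;.\]
Then $q(e(E))=f$, and $U_0$ has rank $u=n-d$. By lemma~\ref{lemma-residue}
and \eqref{equation-euler}, we have
\begin{equation}\label{equation-projective}
\chi_T\bigl(q(e(E)h)\bigr)=q\bigl(e(E)\,\chi_{U_0}(h)\bigr)
\quad\text{for all }h\in\bar R\;.
\end{equation}

Let $s=w+b$, so that $1\leq s\leq i$. Since $b\leq p$,
\[u=w+i(p-1)\geq pw+b(p-1)\geq p(s-1)\;.\]
We may therefore define, as in \S\ref{subsection-iteration}, formal bundles
$U_1,\dots,U_s,N_s$ and a map $I\colon R[t_1,\dots,t_s]\to R$. We put
\[\Phi(h)=q\bigl(e(E)\,I(h)\bigr)\in A\;.\]
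Let $\mathfrak J$ be the ideal of $\bar R[t_1,\dots,t_s]$ generated by the
monomials of degree at least $(i-s)(p-1)$ in the Chern classes of $U_s$. The
theorem follows from the next lemma.

\begin{lemma}
\begin{enumerate}
\item[(1)] The graded subspace $\Phi(\mathfrak J)$ of $\bar A$ contains
$\chi_T^{(i)}(f)$.
\item[(2)] It is stable under all the operators $\chi_T^{(j)}$.
\item[(3)] Each of its homogeneous elements has a homogeneous lift which is
universally divisible by $p^b$.
\end{enumerate}
\end{lemma}

By \eqref{equation-projective}, we have
$\chi_T^{(i)}(f)=q(e(E)v_i(U_0))$. Using
proposition~\ref{proposition-step}~(2) $s$ times, we see that this equals
$\pm\Phi(v_{i-s}(U_s))$, which proves (1).

By \eqref{equation-projective} and proposition~\ref{proposition-step}~(1),
\[\chi_T(\Phi(h))
=\Phi\Bigl(\chi(h)\,v(U_s)\prod_{j=1}^s\frac{t_j}{\chi(t_j)}\Bigr)\;.\]
The element $\chi(c_j(U_s))$ is a series in the Chern classes of $U_s$ whose
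terms have degree at least $j$. So if $h\in\mathfrak J$, all the homogeneous
components of $\chi(h)$ belong to $\mathfrak J$. This proves (2).

The roots of $N_s$ are divisible by $p$, so $U_s$ and $U_s+N_s$ have the
same Chern classes modulo $p$. A homogeneous element of $\mathfrak J$
therefore lifts to a homogeneous sum of terms $Qh$, where $Q$ is a monomial
of degree at least $(i-s)(p-1)$ in the Chern classes of $U_s+N_s$. For such
a monomial, $u-s(p-1)-\deg Q\leq w$.

Let $X$ be a realisation over a perfect field of characteristic $p$. Let $Y$
be the fibre product over $X$ of the bundles of lines in the $V_\alpha$, and
let $M_\alpha$ be the bundle $\OO(1)$ of the $\alpha$-th factor. Then $U_0$
becomes $T_Y-E$, and $q$ becomes the direct image along $Y\to X$. By
proposition~\ref{proposition-geometric}, the class $\Phi(Qh)(X)$ is
divisible by $p^{s-w}=p^b$. This proves (3).

\subsection{Wu's theorem for Chow groups}

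\begin{corollary}\label{corollary-wu}
Let $X$ be a smooth variety of dimension $n$ over a perfect field of
characteristic $p$. Then $v_i(T_X)=0$ in $\CH^{i(p-1)}(X)/p$ whenever
$pi>n$.
\end{corollary}

This is trivial if $i(p-1)>n$. Otherwise it is the case $f=1$ of
theorem~\ref{theorem-lifts}. In characteristic $2$, for instance, the class
$c_1$ is divisible by $2$ on curves, $c_1^2+c_2$ is so in dimension at most
$3$, and $c_1c_2$ in dimension at most $5$.

\section{Completeness of the relations}
\label{section-completeness}

We return to the notation and the assumptions of theorem~\ref{theorem-main}.
Let $B=BU(r_1)\times\cdots\times BU(r_m)$, and grade homology by half the
topological degree. In degrees at most $n$, the ring $A$ coincides with
$H^\star(BU\times B,\Lambda)$. The classical facts on complex cobordism used
in this section can be found in \cite{milnor,stong}.

\subsection{A basis of characteristic classes}

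Let $\mathcal P$ be the quotient of the Steenrod algebra by the two-sided
ideal generated by the Bockstein. It is generated by the reduced powers
$P^i$, where $P^i=\mathrm{Sq}^{2i}$ if $p=2$. It has a basis formed by the
monomials $P^{i_1}\cdots P^{i_l}$ indexed by the admissible sequences
$\iota=(i_1,\dots,i_l)$, that is, those with $i_e\geq pi_{e+1}$. The
\emph{excess} of $\iota$ is
\[\epsilon(\iota)=\sum_e(i_e-pi_{e+1})=i_1-(p-1)(i_2+\dots+i_l)\;.\]
Its degree is $(p-1)\sum i_e=\sum(i_e-pi_{e+1})(p^e-1)$. The generating
series of the admissible sequences, with $y$ counting the excess and $z$ the
degree, is thus
\[S(y,z)=\prod_{e\geq1}\bigl(1-yz^{p^e-1}\bigr)^{-1}\;.\]

We identify $H^\star(BU\times B,\Fp)$ with $H^\star(MU\wedge B_+,\Fp)$ by
means of the Thom class of $-T$. The total reduced power then acts as
$\sigma_T$, so that the conjugate of $P^i$ acts as $\chi_T^{(i)}$. Milnor
proved that $H^\star(MU,\Fp)$ is a free $\mathcal P$-module. The same is
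then true of its tensor product with $H^\star(B,\Fp)$, because $\mathcal P$
is a Hopf algebra. Let $(f_\lambda)$ be a homogeneous basis of this module.
The elements
\[\chi_T^{(i_l)}\cdots\chi_T^{(i_1)}(f_\lambda)\qquad
(\iota\text{ admissible})\]
of degree $j$ form a basis of $\bar A^j$.

For such an element, let $w_1=n-\deg f_\lambda-i_1(p-1)$. Then
$w_1\geq w\geq 0$ and $i_1-w_1=\epsilon(\iota)-w$. By
theorem~\ref{theorem-lifts}, we can choose a lift
$P_{\iota,\lambda}\in A^j$ which is universally divisible by
$p^{\min((\epsilon(\iota)-w)^+,\,p)}$. These lifts form a basis of the
$\Lambda$-module $A^j$. For an integer $\epsilon\geq0$, put
\[\delta(\epsilon)=\bigl(a-(\epsilon-w)^+\bigr)^+\;.\]

\begin{lemma}\label{lemma-lower}
Let $K_1\subset A^j$ be the submodule spanned by the elements
$p^{\delta(\epsilon(\iota))}P_{\iota,\lambda}$. Every element of $K_1$ is
universally divisible by $p^a$.
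\end{lemma}

This is clear if $a\leq p$. Under the other assumption of
theorem~\ref{theorem-main}, we have $\epsilon(\iota)\leq j/(p-1)<w+p+1$, so
that $(\epsilon(\iota)-w)^+\leq p$ and the conclusion is again clear.

\subsection{Test varieties}

A \emph{test datum} is a smooth projective variety $M$ equipped with vector
bundles of ranks $r_1,\dots,r_m$ and with divisor classes $x_1,\dots,x_c$.
The linear form $P\mapsto\deg(P(M)x_1\cdots x_c)$ is an element
$\langle M\rangle$ of $H_\star(BU\times B,\Lambda)$ of degree $\dim M-c$. It
belongs to the ring $H_\star(BU,\Lambda)$ if the bundles are trivial. Taking
the product with a datum whose bundles are trivial corresponds to the
structure of $H_\star(BU\times B,\Lambda)$ as a module over this ring.

The ring $H_\star(BU,\Lambda)$ is polynomial, with one generator in each
positive degree $\nu$. An element of degree $\nu$ can serve as such a
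generator if and only if its value on the $\nu$-th power sum of the roots of
$T$ is a unit. We use the following data, with trivial bundles.
\begin{itemize}
\item If $\nu+1$ is not a power of $p$, we take $\PP^\nu$ when $p$ does not
divide $\nu+1$. Otherwise we take a smooth hypersurface of bidegree $(1,1)$
in $\PP^c\times\PP^{\nu+1-c}$, where $2\leq c\leq\nu-1$ is such that
$\binom{\nu+1}{c}$ is prime to $p$. The power sum is $\nu+1$ in the first
case and $-\binom{\nu+1}{c}$ in the second. We obtain a generator
$\beta_\nu$.
\item If $\nu=p^e-1$, let $V_e\subset\PP^{p^e}$ be a smooth hypersurface of
degree $p$. Its Chern numbers are divisible by $p$, and its power sum is
$p(p^e+1-p^\nu)$. So $\beta_\nu=\langle V_e\rangle/p$ is a generator. We
call these generators \emph{special}.
\item The space $\PP^{p^e}$ with one hyperplane class has power sum $p^e+1$
in degree $p^e-1$. Its class $\mu_e$ is therefore a unit multiple of
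$\beta_{p^e-1}$ modulo decomposable elements.
\item The line $\PP^1$ with one hyperplane class has class $1$.
\end{itemize}

The $H_\star(BU,\Lambda)$-module $H_\star(BU\times B,\Lambda)$ has a basis
$(\gamma)$ formed by the classes of certain products of projective spaces,
equipped with sums of hyperplane bundles and trivial bundles. The monomials
$\omega=\gamma\prod\beta_\nu^{n_\nu}$ form a basis over $\Lambda$. Let
$\epsilon(\omega)$ be the number of special factors of $\omega$, counted
with multiplicity.

To each $\omega$ of degree $j$ we attach a product test datum $M_\omega$, of
dimension $n$ and with $w$ divisor classes. For $\min(\epsilon(\omega),w)$
of the special factors we use $\PP^{p^e}$ with a hyperplane class, and for
the remaining special factors we use $V_e$. For $\gamma$ and the other
factors we use the data which define them. Finally we add
$(w-\epsilon(\omega))^+$ copies of $\PP^1$ with a hyperplane class. Then
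\[\langle M_\omega\rangle=p^{(\epsilon(\omega)-w)^+}\,\omega'\;,\]
where $\omega'$ is obtained from $\omega$ by replacing some factors
$\beta_{p^e-1}$ by $\mu_e$. Filtering by the powers of the augmentation
ideal of $H_\star(BU,\Lambda)$, we see that the $\omega'$ are again a basis
of $\Hom(A^j,\Lambda)$. This proves:

\begin{lemma}\label{lemma-upper}
Let $K_2\subset A^j$ be the submodule on which all the forms
$\langle M_\omega\rangle$ vanish modulo $p^a$. The length of $A^j/K_2$ is
$\sum_\omega\delta(\epsilon(\omega))$, where $\omega$ runs over the
monomials of degree $j$.
\end{lemma}

\subsection{End of the proof}
\label{subsection-end}

We can now prove theorem~\ref{theorem-main}. The data $M_\omega$ exist over
both $\mathbf{C}$ and $\overline{\mathbf{F}}_p$, with the same
characteristic numbers. Each of the conditions (i) and (ii) therefore
implies that $P\in K_2$. In particular, lemma~\ref{lemma-lower} gives
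$K_1\subset K_2$.

The generating series of the monomials $\omega$, counted by $\epsilon$ and
by degree, has the form $G(z)S(y,z)$. That of the pairs $(\iota,\lambda)$
has the form $G'(z)S(y,z)$. For $y=1$, both are the Poincaré series of
$BU\times B$, so $G=G'$. By lemma~\ref{lemma-upper}, the modules $A^j/K_1$
and $A^j/K_2$ thus have the same finite length, and $K_1=K_2$. Hence (i) is
equivalent to $P\in K_1$, and (ii) implies (i).

Conversely, the degree in (ii) depends only on a class in the complex
bordism of $B\times(\mathbf{CP}^\infty)^w$. This bordism group is generated
by products of projective spaces and smooth hypersurfaces of bidegree
$(1,1)$, equipped with sums of hyperplane bundles and trivial bundles. These
exist over $\overline{\mathbf{F}}_p$ with the same characteristic numbers,
so (i) implies (ii).

Finally, let $a=1$. It is clear that (iii) implies (ii). If (i) holds, then
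$P\in K_1$. So $P$ is, modulo $p$, a linear combination of the elements
considered in theorem~\ref{theorem-lifts}. On a closed almost complex
manifold $M$, Wu's formula reads
\[\int_M\chi_T^{(i)}(f)\,y=\int_Mf\,P^i(y)\;.\]
The right hand side vanishes if $y$ has topological degree less than $2i$.
By Poincaré duality, $\chi_T^{(i)}(f)$ vanishes in $H^\star(M,\Fp)$ under
the assumptions of theorem~\ref{theorem-lifts}. The operator $\chi_T$ is
realised on $H^\star(M,\Fp)$ by the inverse of the total reduced power,
followed by multiplication by the total Wu class. Applying further
components of $\chi_T$ therefore still gives zero, which proves (iii).

\begin{remark}
The restriction on $a$ comes only from the bound $b\leq p$ in
theorem~\ref{theorem-lifts}. That bound is imposed by the inequality
\eqref{equation-range}, which makes the exponents $\kappa_i$ nonnegative. I
do not know whether (ii) implies (i) for all $a$.
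\end{remark}

\section{Applications}
\label{section-examples}

\subsection{Segre classes in characteristic $2$}

Let $\alpha(n)$ be the number of nonzero binary digits of $n$. The following
statement is an algebraic form of Massey's theorem on dual Stiefel--Whitney
classes \cite{massey}.

\begin{corollary}
Let $X$ be a smooth variety of dimension $n\geq1$ over a perfect field of
characteristic $2$. The Segre class $\bar c_j(T_X)$ is divisible by $2$ in
$\CH^j(X)$ for every $j>n-\alpha(n)$.
\end{corollary}

We may assume $j\leq n$, and we check condition (ii) of
theorem~\ref{theorem-main}, with $w=n-j<\alpha(n)$. Modulo $2$, the total
Segre class is $\sigma_T(1)$. On a complex projective manifold $M$, Wu's
formula therefore gives
\[\int_M\bar c_j\,x_1\cdots x_w=\int_M\chi(x_1)\cdots\chi(x_w)\;.\]
The degree of each monomial on the right is a sum of $w$ powers of $2$, so
it cannot be equal to $n$.

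\subsection{Cycles on complete intersections}

\begin{corollary}\label{corollary-hypersurface}
Let $X$ be a smooth complete intersection of dimension $n$ in a projective
space over a perfect field of characteristic $p$, and let $h$ be the
hyperplane class. Assume that exactly $c\geq1$ of its equations have degree
divisible by $p$. If $w\geq0$ satisfies
\[n\geq pw+c(p-1)\;,\]
then $h^{n-w}$ is divisible by $p$ in $\CH_w(X)$. In particular, $X$ carries
an integral cycle of dimension $w$ and degree $(\deg X)/p$.
\end{corollary}

We apply theorem~\ref{theorem-lifts} with $F_1=\OO(1)$, $i=w+c$ and $f=h^d$,
where $d=n-w-i(p-1)\geq0$. It shows that $\chi_T^{(i)}(h^d)$ vanishes in
$\CH_w(X)/p$.

The series $\td_\chi(\OO(l))$ is $h/\chi(h)$ if $l$ is prime to $p$, and it
is $1$ otherwise. Hence $v(T_X)=(h/\chi(h))^{n+1+c}$. So
$\chi_T^{(i)}(h^d)=\lambda h^{n-w}$, where $\lambda\in\Fp$ is the
coefficient of $z^{n-w}$ in $\chi(z)^d(z/\chi(z))^{n+1+c}$. The substitution
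$z=y+y^p$ gives
\[\lambda=\Res\;z^{w+c}\,\chi(z)^{d-n-1-c}\,dz
=\Res\;\frac{(1+y^{p-1})^{i}}{y^{i(p-1)+1}}\,dy=1\;,\]
which proves the corollary.

\begin{remark}
For a smooth hypersurface of even degree in characteristic $2$, the
corollary applies to every $w<n/2$. The example of even-dimensional quadrics
shows that this range cannot be enlarged. The situation over $\mathbf{C}$ is
quite different. Griffiths and Harris \cite{griffiths-harris} conjectured
that on a very general threefold in $\PP^4$ of degree at least $6$, the
degree of every curve is a multiple of the degree of the threefold. Paulsen
\cite{paulsen} has proved this for infinitely many degrees, together with
its analogue for subvarieties of positive dimension in hypersurfaces of
higher dimension. By corollary~\ref{corollary-hypersurface}, such a property
fails in characteristic $p$ for \emph{every} smooth hypersurface of
dimension at least $2p-1$ whose degree is divisible by $p$.
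\end{remark}

\end{document}
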